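\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathsf T}
\newcommand{\mm}{\mathsf m}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\step}[1]{\smallskip\noindent\textit{Step #1.}}

\title{Homoclinic tangencies of arbitrary corank and order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
We determine which coranks can be created near a given orbit of homoclinic tangency by $C^r$-small perturbations ($r=1,\ldots,\infty,\omega$). The largest one is the distance from the unstable dimension of the saddle to the nearest index of a dominated splitting over the closure of the orbit. Every admissible corank occurs with all orders. In particular, any corank-$c$ tangency can be perturbed into infinitely many corank-$c$ tangencies of every order, whatever the multipliers are. On an open and dense part of the Newhouse domain, we express the maximal corank through the multipliers of periodic orbits. We also obtain paratangencies of all orders and universal parametric families for these coranks. Mints and Turaev proved density of high order tangencies for corank 1 and, at a bi-focus, for corank 2; their parametric results concern corank 1.

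\tableofcontents

\section{Introduction}

Two integers measure the degeneracy of a homoclinic tangency. The corank counts the common tangent directions of the stable and unstable manifolds, and the order tells how closely the manifolds follow each other in these directions. On a surface the corank is 1, and Gonchenko, Turaev and Shilnikov \cite{GTS01,GTS07} discovered that perturbations of a quadratic tangency have tangencies of all orders. As a result, the return maps approximate arbitrary one-dimensional dynamics. To obtain $c$-dimensional dynamics by this mechanism, one needs high order tangencies of corank $c$.

Open sets with robust tangencies of any corank were built by Barrientos and Raibekas \cite{BR17,BR21} and by Asaoka \cite{As}. Mints \cite{Mi} showed how to raise the order of corank-2 tangencies to a bi-focus, that is, to a saddle whose leading multipliers form two non-real pairs. Recently, Mints and Turaev \cite{MT} proved that every homoclinic tangency gives rise to corank-1 tangencies of all orders, and to corank-2 tangencies of all orders if the saddle is a bi-focus.

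Here we treat all coranks, and replace the bi-focus assumption by conditions which are necessary and sufficient (Theorems \ref{t1}--\ref{t3}). We then extend the results to parametric families (Theorems \ref{t4} and \ref{t5}).

\subsection{Homoclinic tangencies}

Let $\mathcal M$ be a closed analytic manifold of dimension $d$, and let $r=1,\ldots,\infty,\omega$. Closeness in $C^\omega$ means uniform closeness on a fixed small complex neighborhood. We list the multipliers of a saddle periodic orbit $L$ so that $|\sigma_1|\ge\dots\ge|\sigma_d|$, and put $u=\dim W^u(L)$. Continuations of orbits keep their names.

\textbf{Corank and order.} Let the tangent spaces of $W^u$ and $W^s$ at a common point share a $c$-dimensional subspace; $c$ is the \textit{corank}. Eliminating $d-c$ variables from the equations of $W^u\cap W^s$, one is left with an equation $\Phi(t)=0$, where $\Phi:(\R^c,0)\to(\R^c,0)$ and $D\Phi(0)=0$. The tangency has \textit{order} $n$ if the Taylor series of $\Phi$ starts in degree $n+1$. For a family with parameters $\zeta\in\R^\ell$, the same reduction gives the \textit{splitting function} $\Phi(t,\zeta)$. It is defined up to the equivalence
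\begin{equation}\label{equiv}
\Phi(t,\zeta)\sim C(t,\zeta)\,\Phi(\theta(t,\zeta),\zeta),\qquad \theta(0,0)=0,
\end{equation}
with invertible matrices $C$ and $\partial_t\theta$ (see \cite{GS}). Any equivalent germ is also called a splitting function.

\textbf{Main results.} For $c=1$, the following statement is Theorem 1 of \cite{MT}.

\begin{theorem}\label{t1}
Let $f\in\operatorname{Diff}^r(\mathcal M)$ have a homoclinic tangency of corank $c\ge2$ to a saddle $L$. Then $f$ is a $C^r$ limit of diffeomorphisms which, for every $n\in\mathbb N$, have infinitely many orbits of homoclinic tangency to $L$ of corank $c$ and order $n$.
\end{theorem}

Perturbations may also increase the corank, and we can say exactly how much. An invariant splitting $E\oplus F$ over a compact invariant set is \textit{dominated of index $i$} if $\dim E=i$ and $\|Df^N|_{F(z)}\|\cdot\|(Df^N|_{E(z)})^{-1}\|\le\frac12$ for some $N$ and all $z$. The trivial splittings of indices $0$ and $d$ are allowed. For a homoclinic orbit $\Gamma$, set
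\[
\kappa(\Gamma)=\min\{|i-u|:\ L\cup\Gamma\text{ has a dominated splitting of index }i\}.
\]

\begin{theorem}\label{t2}
Let $\Gamma$ be an orbit of homoclinic tangency to a saddle $L$ of $f\in\operatorname{Diff}^r(\mathcal M)$, and let $c\ge2$. The following are equivalent.
\begin{enumerate}
\item[(a)] $c\le\kappa(\Gamma)$.
\item[(b)] For every neighborhood $\mathcal V$ of $L\cup\Gamma$, the map $f$ is a $C^r$ limit of diffeomorphisms with an orbit of corank-$c$ homoclinic tangency to $L$ contained in $\mathcal V$.
\item[(c)] For every such $\mathcal V$, the map $f$ is a $C^r$ limit of diffeomorphisms which, for all $1\le c'\le c$ and $n\in\mathbb N$, have in $\mathcal V$ infinitely many orbits of homoclinic tangency to $L$ of corank $c'$ and order $n$.
\end{enumerate}
If these hold and $r\ge2$, then diffeomorphisms as in (c), with $\mathcal V=\mathcal M$, are dense in an open set whose closure contains $f$.
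\end{theorem}

The corank of $\Gamma$ is at most $\kappa(\Gamma)$ (Lemma \ref{dom}), so Theorem \ref{t1} follows. Also, $\kappa(\Gamma)\ge c$ whenever $L$ has at least $c$ leading stable and $c$ leading unstable multipliers. For a bi-focus, this recovers Theorems 2 and 3 of \cite{MT}.

\textbf{Newhouse regions.} Denote by $\mathcal N(L)$ the interior of the closure of the set of diffeomorphisms with a homoclinic tangency to $L$. The Newhouse Theorem says that, for $r\ge2$, every diffeomorphism with such a tangency lies in the closure of $\mathcal N(L)$; see \cite{Ne,GTS93,PV,Ro} and \cite[Proposition 1.1]{MT}. We use it only for the last assertion of Theorem \ref{t2}.

Two saddles are \textit{related} if they coincide or are joined by transverse heteroclinic orbits in both directions. We call an index $i\ne u$ \textit{focal} if some saddle related to $L$ has $\sigma_i=\overline{\sigma}_{i+1}\notin\R$ and no other multiplier of this modulus. This is an open condition, and different indices may use different saddles. Put
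\[
J_c=\{i:0<|i-u|<c\},
\]
and let $c(f)$ be the largest $c\le\min(u,d-u)$ such that all $i\in J_c$ are focal. The function $c(\cdot)$ is bounded, integer-valued and lower semicontinuous. Hence it is locally constant on an open and dense set.

\begin{theorem}\label{t3}
Let $\mathcal U\subset\mathcal N(L)$ be open.
\begin{enumerate}
\item If $c(f)\le c$ on $\mathcal U$, then no $f\in\mathcal U$ has a homoclinic tangency to $L$ of corank larger than $c$.
\item If $c(f)\ge c\ge2$ on $\mathcal U$, then diffeomorphisms with infinitely many homoclinic tangencies to $L$ of every corank $c'\le c$ and every order are dense in $\mathcal U$. If $\Omega\supset L$ is a basic set that continues over $\mathcal U$, then one can have such tangencies between $W^u(\mathcal O_1)$ and $W^s(\mathcal O_2)$ for all pairs of periodic orbits in $\Omega$ at once.
\end{enumerate}
\end{theorem}

Together with the case $c=1$ from \cite{MT}, this shows that $c(f)$ is the exact maximal corank on an open and dense subset of $\mathcal N(L)$, and that it is attained with all orders.

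One would like to read $c(f)$ off the dominated splittings of the whole homoclinic class. We do not do this. It would require that every lack of domination on the class can be traced to periodic orbits and their connections. Such results exist in $C^1$ \cite{BCDG}; for $r\ge2$ the question is close to a conjecture of Gourmelon \cite{Go}.

\subsection{Paratangencies}

We consider families $(f_\zeta)$, with $\zeta$ in a closed ball of $\R^\ell$, which are $C^r$ jointly in the coordinates and the parameters. The next theorem says that every finite jet of a splitting function can be realized.

\begin{theorem}\label{t4}
Let $f_0\in\mathcal N(L)$, $c(f_0)\ge2$ and $1\le c\le c(f_0)$. Let $n\in\mathbb N$, and let $\Phi:\R^c\times\R^\ell\to\R^c$ be a polynomial with $\Phi(0,0)=0$ and $\partial_t\Phi(0,0)=0$. Then $(f_\zeta)$ is a $C^r$ limit of families which have, at $\zeta=0$, a homoclinic tangency to $L$ with the splitting function $\Phi(t,\zeta)+O(|(t,\zeta)|^{n+1})$.
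\end{theorem}

Take $\Phi_j=t_j^{n_0+1}+\zeta_1^{m+1}$ for $j=1,\ldots,c$, and $n>\max(n_0,m)$. This gives a tangency of corank $c$ and order $n_0$ whose splitting coefficients vanish to order $m$ in $\zeta$, that is, a \textit{paratangency} of order $m$. Theorem 5 of \cite{MT} provides paratangencies of corank 1. Robust paratangencies to a fixed order were found earlier in particular open sets of families \cite{Be,BR21}.

\subsection{Universal dynamics}

Let $r\le\infty$ and $\ell\ge0$. Following \cite[Appendix]{MT}, we call a family \textit{cross $c$-universal} if it has the following property. For every smooth $\Psi:\R^c\times\R^\ell\to\R^c$, there are a rescaled parameter $Z$ and $Z$-dependent local coordinates $(X,Y,V)\in\R^{d-u}\times\R^c\times\R^{u-c}$ in which some iteration is given by
\begin{equation}\label{cross}
\overline Y=\Psi(Y,Z)+\ldots,\qquad(\overline X,V)=\ldots
\end{equation}
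Here the dots are functions of $(X,Y,\overline V,Z)$ which can be made arbitrarily $C^r$-small on the product of unit balls.

\begin{theorem}\label{t5}
Let $r\le\infty$ and $c\ge2$. Consider the open set of families such that, for some $\zeta$, one has $f_\zeta\in\mathcal N(L)$, $c(f_\zeta)\ge c$, and the multipliers of $L$ satisfy $|\sigma_{u-c+1}\cdots\sigma_{u+c}|<1$. A $C^r$-generic family in this set is cross $c$-universal.
\end{theorem}

If the product is larger than 1, the theorem applies to the inverse maps. Universality was obtained in \cite{MT} for $c=1$, and for $c=2$ when $\ell=0$ and $L$ is a bi-focus. That paper also covers analytic universality, which we do not consider.

\textbf{On the proofs.} Section \ref{s2} reduces most perturbation problems to multiplication of jets. Section \ref{s3} uses this to build saddles whose derivative is scalar on the $c$ leading stable and the $c$ leading unstable directions. Section \ref{s4} turns the lack of domination along one orbit into focal indices while keeping a tangency. Section \ref{s5} raises the corank and the order.

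Several ideas come from earlier work. Producing homotheties by permuting eigendirections is due, in $C^1$, to Bonatti, D\'\i az and Pujals \cite{BDP}. Making non-dominations robust by $C^r$ perturbations was announced, with sketches of proofs, by Gourmelon \cite{Go}; Proposition \ref{robust} is a version of his statement for one tangency. Merging two tangencies to cancel one Taylor coefficient is the scheme of \cite{GTS07,Mi,MT}. Analytic perturbations are obtained from smooth ones as in \cite{BT,GTS07}.

\section{Perturbations of connections}\label{s2}

Unless stated otherwise, $f=(f_\zeta)$ is a $C^\infty$ or analytic family with $\ell\ge0$ parameters. Orbits and multipliers are those of $f_0$. Jets are taken in the coordinates and $\zeta$ together, at $\zeta=0$. All saddles have unstable dimension $u$.

We fix an open set $\mathcal V\supset L$ and use only orbits contained in $\mathcal V$, also in the definitions of related saddles and focal indices. Every new orbit will be close to a finite union of old ones, so it will lie in $\mathcal V$ too.

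\subsection{Connections and domination}

An index $i$ is a \textit{gap} of a saddle if $|\sigma_i|>|\sigma_{i+1}|$. The gaps divide the multipliers, and the tangent space, into \textit{blocks}. A \textit{connection} from $P$ to $P'$ is a non-periodic orbit in $W^u(P)\cap W^s(P')$.

If $i$ is a gap of $P$, then the invariant subspace of $\sigma_1,\ldots,\sigma_i$ extends uniquely to a continuous invariant bundle $E_i$ over $W^u(P)$. If $i$ is a gap of $P'$, then the subspace of $\sigma_{i+1},\ldots,\sigma_d$ extends to a bundle $F_i$ over $W^s(P')$. Each of the two families of bundles is nested, with $E_u=TW^u$ and $F_u=TW^s$. A connection is \textit{$i$-degenerate} if $E_i\cap F_i\ne0$ along it.

\begin{lemma}\label{dom}
Let $\Gamma$ be homoclinic to $L$; here $f$ need only be $C^1$. For $0<i<d$, the set $L\cup\Gamma$ has a dominated splitting of index $i$ if and only if $i$ is a gap of $L$ and $\Gamma$ is not $i$-degenerate. Any homoclinic tangency to $L$ of a $C^1$-close map, whose orbit lies in a small neighborhood of $L\cup\Gamma$, has corank at most $\kappa(\Gamma)$.
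\end{lemma}

\begin{proof}
A dominated splitting is spectral on $L$, so it equals $E_i\oplus F_i$ on $\Gamma$. Conversely, if $E_i\cap F_i=0$, then $E_i$ and $F_i$ converge to the spectral subspaces at both ends of $\Gamma$. This continuous splitting is dominated, since $\Gamma$ spends a finite time outside any neighborhood of $L$.

If $i\le u$, then $E_i$ has codimension $u-i$ in $TW^u$, and $F_i\supset TW^s$. Hence $E_i\cap F_i=0$ gives $\dim(TW^u\cap TW^s)\le u-i$. The case $i\ge u$ is symmetric, and the bounds for $i=0,d$ are trivial. Finally, dominated splittings persist on nearby invariant sets of nearby maps.
\end{proof}

The \textit{position of order $n$} of a connection consists of the $n$-jets of $W^u$ and $W^s$ at one of its points, together with the spaces $E_i,F_i$ there, up to $\zeta$-dependent changes of coordinates. It determines the degenerate indices and the $n$-jet of the splitting function.

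\subsection{Free unfoldings}

Embed $\mathcal M$ analytically in a Euclidean space, and let $\operatorname{pr}$ be the analytic retraction of a tubular neighborhood. An \textit{unfolding} is a family $f_\varepsilon=\operatorname{pr}(f+\sum\varepsilon_jX_j)$, where the finitely many $X_j$ are polynomial in the ambient coordinates and $\zeta$. Then $f_\varepsilon\to f$ as $\varepsilon\to0$ in $C^\infty$, and in $C^\omega$ if $f$ is analytic.

A saddle is \textit{nonresonant} if the logarithms of the distinct moduli of its multipliers are independent over $\mathbb Q$. Then $|\sigma_i|\ne|\sigma^\alpha|$ for all $|\alpha|\ge2$. We use the Sternberg theorem with parameters \cite{Ta,IY}: for every $s<\infty$, near such a saddle, the return map of a $C^\infty$ family is linear in a chart that is $C^s$ jointly in the coordinates and the small parameters. We write it as $z\mapsto D(\zeta,\varepsilon)z$. We take $D$ block diagonal, with the blocks ordered by decreasing moduli. The local invariant manifolds are the coordinate subspaces $E^u$ and $E^s$.

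Let $\Gamma$ connect two nonresonant saddles. Choose its points $M^-\in E^u$ and $M^+\in E^s$ in their charts, and let $G$ be the iteration of $f_\varepsilon$ which, at $(\zeta,\varepsilon)=0$, takes $M^-$ to $M^+$. The \textit{transition} $T$ is the $n$-jet in $(z,\zeta)$ of $G(M^-+z)-M^+$. Its \textit{matrix} is $\T=\partial_zT(0,0)$. Denote by $\Delta_i$ the leading principal minor of size $i$. In the charts, $E_i$ is spanned by the first $i$ basis vectors and $F_i$ by the others. So, for a common gap $i$,
\[
\Gamma\text{ is $i$-degenerate}\iff\Delta_i(\T)=0 .
\]

\begin{lemma}\label{unfold}
Take finitely many saddles, and two disjoint finite sets of connections between them, called active and protected. Assume that the ends of the active connections are nonresonant, and fix $n$. There exist an unfolding, linearizing charts of any prescribed finite smoothness, and a submanifold $\mathcal E\ni0$ of parameters $\varepsilon$ such that:
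\begin{enumerate}
\item on $\mathcal E$, the protected connections persist and keep their positions of order $n$;
\item the $n$-jets in $\zeta$ of the derivatives $D$ of the return maps, together with the transitions of the active connections, form a submersion on $\mathcal E$ at $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first normalize the charts to be tangent to fixed local coordinates at the continuation of each saddle. The passage to block diagonal form is a linear change depending only on $D$, and can be made at the end.

\step1 The jets of the matrices $D$ are submersive functions of finite jets of $X$ at the saddles. So finitely many polynomials $X_j$ vary them freely. For large $s$, let $\mathcal X$ be the space of $C^s$ maps $X$ whose $s$-jets vanish at all points of the saddles, at $\zeta=0$. Such $X$ do not change the $n$-jets of $D$. The polynomials in $\mathcal X$ are dense in it, by $C^s$ approximation followed by a small correction of finitely many jets. We will show that the variation of the remaining data is a continuous linear map of $\mathcal X$ onto a finite-dimensional space. It is then onto on polynomials as well, and the lemma follows from the Implicit Function Theorem.

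\step2 Near a point of a protected connection, choose coordinates, depending smoothly on the perturbation, in which $W^s$ and the spaces $F_i$ at the origin are fixed. Record the $n$-jet of $W^u$, as a graph over the unperturbed one, and the spaces $E_i$ at its point above the origin. If these data are constant, so is the position. The bundles $E_i,F_i$ are invariant manifolds of hyperbolic periodic orbits of the induced maps on Grassmann bundles. Thus, by the smooth dependence of invariant manifolds on the map, the data are $C^1$ functions of $X\in C^s$ for large $s$.

\step3 For $X\in\mathcal X$, let $\xi=\partial_\varepsilon f_\varepsilon\circ f^{-1}|_{\varepsilon=0}$. The variation of an active transition, viewed as the jet of a vector field at $(M^+,0)$, is
\begin{equation}\label{mel}
\sum_{m\in\mathbb Z}j^n(f^m_*\xi).
\end{equation}
Indeed, $f_*^m$ acts on $n$-jets with norm at most $C^{|m|}$, where $C$ does not depend on $s$. At distance $\rho$ from a saddle, $j^n\xi=O(\rho^{s-n})\|X\|_{C^s}$. So, for large $s$, the series converges and is continuous in $X$.

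Let the vector field $Z$ be the variation of the inverse chart at a saddle of period $b$. By nonresonance, the Taylor coefficients of the normalized chart are determined by those of the map. Hence $Z$ vanishes at the saddle to order at least $s-1$. Differentiating the conjugacy gives $Z=f^b_*Z+\sum_{m=0}^{b-1}f^m_*\xi$, as $n$-jets at points with $\zeta=0$. We iterate this identity, and the remainders tend to zero by the same estimate. This yields $Z=\sum_{m\ge0}f_*^m\xi$ at $M^-$ and $Z=-\sum_{m<0}f_*^m\xi$ at $M^+$. If $G$ is the $N$-th iteration, its variation in the charts is $f^N_*Z+\sum_{m=0}^{N-1}f^m_*\xi-Z$, which is \eqref{mel}. Note that \eqref{mel} does not involve the charts, so the polynomials can be chosen before the charts.

\step4 A point of a connection is isolated in the union of all the orbits considered. A field $\xi$ supported near it affects only the data of that connection. It changes \eqref{mel} arbitrarily. For a protected connection, it moves $W^u$ and $E_i$ by an arbitrary local flow and leaves $W^s$ and $F_i$ unchanged. This proves surjectivity.
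\end{proof}

\textbf{Convention.} From now on, a \textit{perturbation} is a finite succession of arbitrarily small perturbations given by Lemma \ref{unfold}. It may be required to protect, to any order, any finite set of connections other than those used in the construction. It changes the matrix $D$ of a saddle only when we say so. Hence the constructions below can be repeated without destroying what has already been built.

Multiplying $D$ by a scalar on each block, we can make any saddle nonresonant. We can also make it \textit{regular}, meaning nonresonant with pairwise distinct multipliers, without changing its gaps. To do so, put $D$ in a real block triangular form, turn pairs of equal real multipliers into non-real pairs of the same modulus, and separate the arguments. In a suitable basis, each block of a regular saddle is a multiple of an orthogonal matrix.

\subsection{Gluing}

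Write $z=(y,x)\in E^u\times E^s$ and $D=\diag(B,A)$.

\begin{lemma}\label{glue}
Let $\Gamma_1,\ldots,\Gamma_m$ be distinct active connections with transitions $T_j$, each ending at the saddle where the next one starts. Let $T_j'$ be jets close to $T_j$, with $T_j'(0,0)=0$. Let $D_j'$ be block diagonal jets close to the matrices of the intermediate saddles, equal when the saddles are equal. Let the integers $k_j$ be large. Then, for some small $\varepsilon\in\mathcal E$, the saddles have the matrices $D'_j$ and there is a connection with the transition
\[
T_m'\circ (D_{m-1}')^{k_{m-1}}\circ T'_{m-1}\circ\dots\circ(D_1')^{k_1}\circ T_1' .
\]
If the chain is closed, one can obtain instead a periodic orbit whose return map has the jet $(D_m')^{k_m}\circ T_m'\circ\dots\circ(D'_1)^{k_1}\circ T_1'$. If, moreover, all $\Gamma_j$ are transverse, this orbit is a saddle related to those of the chain.
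\end{lemma}

\begin{proof}
Let $M_j^+=(0,x^+)$ and $M_{j+1}^-=(y^-,0)$. Put $p_j=(B^{-k_j}y^-,x^+)$ and $q_{j+1}=(y^-,A^{k_j}x^+)$. These points depend on $(\zeta,\varepsilon)$ and converge, with derivatives, to $M_j^+$ and $M^-_{j+1}$. The local map takes $p_j+z$ exactly to $q_{j+1}+D^{k_j}z$. For an open chain, put $q_1=M_1^-$ and $p_m=M_m^+$. The jets of $G_j(q_j+z)-p_j$ converge to the transitions, in $C^1$ as functions of $\varepsilon$. By Lemma \ref{unfold}, we can give them the values $T_j'$, and the matrices the values $D_j'$. The last assertion holds because a finite cycle of transverse connections is contained in a basic set.
\end{proof}

\begin{lemma}\label{transfer}
Let $\Gamma$ be a tangency connecting $P_1$ to $P_2$, and let $P_j'$ be related to $P_j$. For any $n$, a perturbation replaces $\Gamma$ by a connection from $P_1'$ to $P_2'$ with the same $n$-jet of the splitting function. Apart from making the four saddles nonresonant, it keeps their matrices.
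\end{lemma}

\begin{proof}
Glue $\Gamma$ to transverse connections from $P_1'$ to $P_1$ and from $P_2$ to $P_2'$, with transitions $T_{in}$ and $T_{out}$. Omit one of them if $P_j'=P_j$. The jets $D^kT_{in}(E^u)$ and $D^{-k}T_{out}^{-1}(E^s)$ tend to $E^u$ and $E^s$. Choose jets $\theta_1,\theta_2\to id$ such that $\theta_1$ takes the first of them to $E^u$, and $\theta_2$ takes $E^s$ to the second. Use $T'=\theta_2\circ T\circ\theta_1$.
\end{proof}

\section{Saddles with prescribed multipliers}\label{s3}

In this section and the next, only $f_0$ is involved, and $D$ stands for its value at $\zeta=0$. We modify transitions by composing them with maps that do not depend on $\zeta$.

\subsection{Transition matrices}

\begin{lemma}\label{delete}
In Lemma \ref{glue}, let two consecutive matrices be $\T_j=N^-\T'$ and $\T_{j+1}=\T''N^+$. Here $N^-$ and $N^+$ are block lower and block upper unitriangular for the saddle between them. Then the perturbation can be chosen so that $N^+$ and $N^-$ are deleted from the product. This can be done at all passages at once.
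\end{lemma}

\begin{proof}
Put $a=(N^+)^{-1}\,[D^k(N^-)^{-1}D^{-k}]\,N^+$ and $b=[D^{-k}N^+D^k]^{-1}$. Both tend to $I$, uniformly over block diagonal matrices near $D$, and $N^+aD^kbN^-=D^k$. Replace $\T_{j+1}$ by $\T_{j+1}a$ and $\T_j$ by $b\T_j$.
\end{proof}

Let $s_i(t)$ be the identity matrix whose $2\times2$ block in rows and columns $i,i+1$ is replaced by
\begin{equation}\label{sl2}
\begin{pmatrix}t&1\\1&0\end{pmatrix}
=\begin{pmatrix}1&0\\1/t&1\end{pmatrix}\begin{pmatrix}t&0\\0&-1/t\end{pmatrix}\begin{pmatrix}1&1/t\\0&1\end{pmatrix};
\end{equation}
the factorization holds for $t\ne0$. Thus $s_i=s_i(0)$ is a transposition. Every invertible matrix has a Bruhat decomposition $N^-\pi\delta N^+$, with unitriangular $N^\pm$, a permutation matrix $\pi$ and a diagonal $\delta$. We call $\pi$ its \textit{type} and $\pi\delta$ its \textit{monomial part}.

\begin{lemma}\label{cox}
Let $\T$ be invertible, with $\Delta_i(\T)=0$ for all $i\in I$. Then $\T$ is a limit of matrices $\T(0)$, where
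\begin{equation}\label{coxeq}
\T(t)=N^-s_{i_1}(t_{i_1})\cdots s_{i_p}(t_{i_p})\,\delta N^+
\end{equation}
and $i_1,\ldots,i_p$ is an ordering of $I$. There are constants $C_i\ne0$ such that $\Delta_i(\T(t))=C_it_i$ for $i\in I$, and $\Delta_i(\T(t))=C_i$ for $i\notin I$.
\end{lemma}

\begin{proof}
For $i\in I$, the type $\pi$ of $\T$ does not preserve $\{1,\ldots,i\}$. So $s_i$ occurs in a reduced word for $\pi$. Keep one occurrence of each such letter and erase all other letters. This gives $\pi'\le\pi$ in the Bruhat order. Matrices of type $\pi$ are then limits of matrices of type $\pi'$. Indeed, it suffices to check this when $\pi$ and $\pi'$ differ by a transposition, where it follows from \eqref{sl2} as $t\to0$. The formula for $\Delta_i$ holds because all the factors between $N^-$ and $N^+$, except $s_i(t_i)$, are block diagonal with respect to the cut at $i$.
\end{proof}

\subsection{Focal indices and degenerate connections}

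We call a nonresonant saddle \textit{simple} if its multipliers are real and have distinct moduli. The first lemma is in the spirit of \cite{BV}.

\begin{lemma}\label{simple}
If a saddle $Q$ has a transverse homoclinic orbit, then a perturbation, which may change the matrix of $Q$, creates a simple saddle related to $Q$. Its Lyapunov exponents are arbitrarily close to those of $Q$.
\end{lemma}

\begin{proof}
Make $Q$ nonresonant, with every block a real multiplier or a non-real pair. Perturb the transition matrix to $N^-\mm N^+$, where $N^\pm$ are block unitriangular, $\mm$ is block diagonal, and no $2\times2$ block $\mm_b$ is a multiple of an orthogonal matrix. Choose a unit vector $v$ with $|\mm_bv|^2\ne|\det\mm_b|$, and a rotation $R_b$ taking $\mm_bv$ to a multiple of $v$. Then $R_b\mm_b$ has real eigenvalues of different moduli. Change the arguments of the multipliers by $O(1/k)$, so that $D^k$ is a multiple of $R_b$ on each such block. Lemmas \ref{glue} and \ref{delete} give a related saddle with matrix conjugate to $D^k\mm$. For large $k$, its multipliers are real with distinct moduli. Finally, make it nonresonant.
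\end{proof}

\begin{lemma}\label{equal}
Let a simple saddle $P$ be related to a saddle $Q$ with a block $|\sigma_a|=\dots=|\sigma_b|$, $a<b$. A perturbation creates a transverse homoclinic orbit of $P$ which is $i$-degenerate for all $a\le i<b$. It changes the matrix of $Q$, but does not split its other blocks.
\end{lemma}

\begin{proof}
Make $Q$ regular. Take transverse connections from $P$ to $Q$ and back. Perturb their matrices to $N^-\mm_{in}N^+$ and $\widetilde N^-\mm_{out}\widetilde N^+$, where the blocks are those of $Q$, and $\mm_{in},\mm_{out}$ are generic block diagonal matrices. By Lemma \ref{delete}, we can create a homoclinic orbit of $P$ whose matrix has the leading minors of $\mm_{out}D^k\mm_{in}$. In particular, it is transverse.

The given block is a sum of invariant planes and at most two invariant lines, whose multipliers have opposite signs. The vectors $v=\mm_{in}e_a$ and $v'=\mm_{out}^{-1}e_b$ have non-zero components in each of them. Multiply each multiplier of the block by $e^{\tau/k}$, with bounded $\tau$, complex for a plane and real for a line, so that $D^kv=\pm|\sigma_a|^kv'$. The signs on the two lines are matched by the choice of $\pm$ and of the parity of $k$. Now $\mm_{out}D^k\mm_{in}$ takes $e_a$ to a multiple of $e_b$. So its minors $\Delta_i$ vanish for $a\le i<b$.
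\end{proof}

In particular, if $i$ is focal and $P$ is a simple saddle related to $L$, we can create any number of homoclinic orbits of $P$ of type $s_i$. Here we use Lemma \ref{cox} with $I=\{i\}$, and the fact that $i$ stays focal. The next lemma is a converse.

\begin{lemma}\label{focal}
Let a simple saddle $P$, related to $L$, have a transverse homoclinic orbit $\Gamma$ which is $i$-degenerate for all $i\in I$. Then a perturbation makes all $i\in I$ focal.
\end{lemma}

\begin{proof}
\step1 We first distribute the degeneracies among different orbits. Take another transverse homoclinic orbit $\Gamma_a$, and perturb its matrix $\T_a$ so that no leading minor vanishes. By Lemmas \ref{unfold} and \ref{cox}, there is a continuous family of perturbations, with $t$ in an arbitrarily small cube around $0$, in which the matrix of $\Gamma$ is \eqref{coxeq}, while $\T_a$ and $D$ are constant.

For large $k$, there is a transverse homoclinic orbit $\Gamma^k(t)$, continuous in $t$, which follows $\Gamma$, makes $k$ returns near $P$, and follows $\Gamma_a$. Its matrix is $\T^{(k)}(t)=(\T_a+o(1))D^k(\T(t)+o(1))$. Since $i$ is a gap, $\bigwedge^iD^k/\Delta_i(D)^k$ tends to the projection onto $e_1\wedge\dots\wedge e_i$. Therefore, uniformly on the cube,
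\begin{equation}\label{sep}
\Delta_i(\T^{(k)}(t))/\Delta_i(D)^k\longrightarrow\Delta_i(\T_a)\,C_i\,t_i,\qquad i\in I.
\end{equation}
Choose distinct large integers $k_i$. By the Poincar\'e--Miranda theorem, there is $t$ such that $\Gamma^{k_i}(t)$ is $i$-degenerate for every $i\in I$. We treat these orbits one at a time, protecting the others.

\step2 By Lemma \ref{cox}, we may now assume that $\Gamma$ has type $s_i$. Take a transverse homoclinic orbit $\Gamma'$ that follows $\Gamma$ three times, and perturb its matrix to the identity type. By Lemma \ref{delete}, the cycle $\Gamma,\Gamma'$ gives a related saddle with matrix $D^{k+e}\delta'D^ks_i\delta$. Here $\delta,\delta'$ are diagonal, and $e\in\{0,1\}$ is at our disposal. The $2\times2$ block at $i,i+1$ is antidiagonal. Its eigenvalues have modulus of order $|\sigma_i\sigma_{i+1}|^k$, while the other multipliers are of order $|\sigma_j|^{2k}$. So they occupy places $i,i+1$. They are non-real if the determinant of the block is positive.

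If $\sigma_i\sigma_{i+1}<0$, we make it positive by the choice of $e$. Otherwise, note that orbits near $P\cup\Gamma$ have dominated splittings of indices $i\pm1$, by Lemma \ref{dom}. The passages near $P$ preserve the orientation of the two-dimensional bundle between them. Each round along $\Gamma$ acts on this orientation by the same sign, and there are four rounds. So the determinant is positive.
\end{proof}

\subsection{Scalar saddles}

We call a nonresonant saddle \textit{$c$-scalar} if its leading unstable and leading stable blocks are $\gamma I_c$ and $\lambda I_c$, with $\gamma>1>\lambda>0$.

\begin{lemma}\label{scalar}
Let $L$ have a transverse homoclinic orbit, and let all $i\in J_c$ be focal. Then a perturbation creates a $c$-scalar saddle related to $L$. If $|\sigma_{u-c+1}\cdots\sigma_{u+c}|<1$ for $L$, then one can have $\lambda\gamma<1$.
\end{lemma}

\begin{proof}
Obtain a simple saddle $P$ from $L$ by Lemma \ref{simple}. Below, $D$ and $\sigma_j$ refer to $P$. The transpositions $s_i$, $i\in J_c$, generate the group $W$ of all permutations of each of the sets $\{u-c+1,\ldots,u\}$ and $\{u+1,\ldots,u+c\}$. We call the corresponding coordinate subspaces central.

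\step1 Choose a word in these generators whose product is the identity and whose partial products run through all of $W$. By Lemma \ref{equal}, create a list of distinct homoclinic orbits of $P$ with the types given by the letters. Append one more orbit of type $s_i$ for each $i\in J_c$. In the appended orbits, replace $s_i$ by $s_i(t_i)$, with small $t_i\ne0$. By \eqref{sl2}, the monomial part becomes a fixed diagonal matrix times
\[
h_i(t_i)=\diag(1,\ldots,1,t_i,1/t_i,1,\ldots,1).
\]
All these orbits are transverse, since $u\notin J_c$. Close the list into a cycle and delete the unitriangular factors. We get a related saddle with the diagonal matrix
\begin{equation}\label{prod}
\Pi=\Pi_0\prod_{i\in J_c}h_i(t_i)\prod_{\pi\in W}(\pi^{-1}D\pi)^{K_\pi}.
\end{equation}
Here $K_\pi$ is the total length of the passages made when the partial product is $\pi$. These numbers can be arbitrary large integers, and $\Pi_0$ depends neither on them nor on $t$.

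We may assume that $\Pi_0$ has positive determinant on both central subspaces. Indeed, among five such lists, two give the same pair of signs. Join these two into one cycle, and fix the parameters $t_i$ of one of them.

\step2 The products $\prod h_i(\tau_i)$, with $\tau_i\in\R\setminus\{0\}$, give all diagonal matrices of determinant 1 on each central subspace. Choose $\tau_i$ so that $\Pi_0\prod h_i(\tau_i)$ is a positive scalar on each of them. Take large even numbers $n_i$, and put $t_i=\tau_i(\sigma_{i+1}/\sigma_i)^{n_i}$, which is small. Then take a much larger even number $K$, and set
\[
K_{id}=K+\textstyle\sum n_i,\qquad K_{s_i}=K-n_i,\qquad K_\pi=K\ \text{ for all other }\pi .
\]
Since $D(s_iDs_i)^{-1}=h_i(\sigma_i/\sigma_{i+1})$, formula \eqref{prod} becomes
\[
\Pi=\Pi_0\prod_i h_i(\tau_i)\prod_{\pi\in W}(\pi^{-1}D\pi)^K .
\]
This is a positive scalar on each central subspace. As $K\to\infty$, the two scalars are of order $|\sigma_{u-c+1}\cdots\sigma_u|^{K|W|/c}$ and $|\sigma_{u+1}\cdots\sigma_{u+c}|^{K|W|/c}$. The other entries are of order $|\sigma_j|^{K|W|}$. So the central subspaces are the leading blocks, and the claim about $\lambda\gamma$ follows. It remains to make the saddle nonresonant by scaling its blocks.
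\end{proof}

\section{Two-round orbits near a tangency}\label{s4}

Lemma \ref{glue} uses up the connections that it glues. In this section, we create new orbits near a tangency and keep the tangency.

\subsection{Existence of two-round orbits}

Let $\Gamma$ be a corank-1 homoclinic tangency to a regular saddle. Let $(\phi(Y),x(Y))\in E^u\times E^s$ be the image, under the global map, of the point $M^-+Y\in E^u$. After a perturbation of the 2-jet, $\phi$ is a fold. Then there are coordinates $(Y_1,Y')$ in the source and $(\psi,\psi')$ in the target such that
\[
\psi\circ\phi=Y_1^2,\qquad\psi'\circ\phi=Y'.
\]
The hypersurface $\{\psi=0\}$ is the set of critical values of $\phi$. We take $\psi$ to be, up to sign, one coordinate minus a function of the others. Then the $(n-1)$-jet of $\psi$ is determined by the $n$-jet of $\phi$, and does not change when $\phi$ is reparametrized in the source.

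Let $\Gamma_a$ be either $\Gamma$ or a transverse homoclinic orbit. A \textit{two-round orbit} is a homoclinic orbit that follows $\Gamma$, makes $k$ returns near the saddle, and follows $\Gamma_a$. It is required to pass through fixed small closed neighborhoods of $M^+\in\Gamma$ and $M_a^-=(y_a,0)\in\Gamma_a$.

\begin{lemma}\label{two}
The following holds for maps close to $f$ and large $k$.
\begin{enumerate}
\item Let $f_\tau$, $0\le\tau\le\tau_0$, be a path of maps. If a two-round orbit exists at $\tau_0$ but not at $0$, then there is a two-round tangency at some $\tau>0$.
\item Let $\Gamma_a$ be transverse, and let $\Gamma$ remain a fold tangency. Suppose that, for some $\rho>1$, the functions $\rho^k\psi(B^{-k}y)$ are bounded in $C^1$ and bounded away from zero near $y_a$. If they are negative, there is no two-round orbit. If they are positive, there is a unique one with $Y_1>0$. It is transverse, depends continuously on the map, and has $Y\to0$ as $k\to\infty$.
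\end{enumerate}
\end{lemma}

\begin{proof}
The points $M^+$ and $M_a^-$ are isolated intersections of the corresponding pieces of $W^u$ and $W^s$. For large $k$, a two-round orbit is close to $E^s$ near $M^+$, and close to $E^u$ near $M_a^-$. Hence it avoids the boundaries of the chosen neighborhoods. By compactness, there is a least $\tau$ with a two-round orbit. This $\tau$ is positive, and the orbit cannot be transverse. This proves the first claim.

For the second, write $W^s$ near $M_a^-$ as $y=\beta(x)$. Two-round orbits are the solutions of
\[
Y_1^2=\psi\big(B^{-k}\beta(A^kx(Y))\big),\qquad Y'=\psi'\big(B^{-k}\beta(A^kx(Y))\big).
\]
In the negative case, there are none. In the positive case, take the square root of the first equation. Both right-hand sides then tend to zero in $C^1$, and the contraction principle gives a unique solution, which is nondegenerate.
\end{proof}

\subsection{From lack of domination to focal indices}

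\begin{proposition}\label{robust}
Let $\Gamma$ be a homoclinic tangency to $L$. Let $I\not\ni u$ be a set of indices for which $L\cup\Gamma$ has no dominated splitting. After a perturbation, $L$ has a homoclinic tangency and a transverse homoclinic orbit, and all $i\in I$ are focal.
\end{proposition}

\begin{proof}
Make $L$ regular, keeping its gaps and protecting $\Gamma$. Let $I_0\subset I$ consist of the gaps of $L$. By Lemma \ref{dom}, $\Gamma$ is $i$-degenerate for all $i\in I_0$. In Steps 1--3, we keep $D$ fixed and reach the following situation:
\begin{itemize}
\item[$(*)$] $L$ has a homoclinic tangency and a transverse homoclinic orbit, and for each $i\in I_0$ some transverse homoclinic orbit is $i$-degenerate.
\end{itemize}
We work with jets of an order $n\ge2$ such that $|\sigma_u|^n>|\sigma_1|$.

Each of these steps starts with the same preparation. By Lemma \ref{cox}, applied to $I_0\cup\{u\}$, we perturb the matrix of $\Gamma$ to $\T(0)$ from \eqref{coxeq}. The corank is then 1, and we make $\phi$ a fold. Consider a short path $f_\tau$ on which the matrix is $\T(t)$ with $t_u=\tau$ and all other $t_i=0$. For $\tau>0$, the orbit $\Gamma$ is transverse and $i$-degenerate for all $i\in I_0$. So two-round orbits exist at the end of the path for all large $k$. By the first part of Lemma \ref{two}, we have an alternative:
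\begin{equation}\label{alt}
\text{either $(*)$ holds for some $f_\tau$, or $f$ has two-round orbits for all large $k$.}
\end{equation}

\step1 Apply \eqref{alt} with $\Gamma_a=\Gamma$. Unless $(*)$ is reached, $f$ has a second homoclinic orbit. From now on, $\Gamma_a$ denotes this orbit. Protecting $\Gamma$, we perturb its matrix so that no leading minor vanishes. In particular, $\Gamma_a$ is transverse.

\step2 We move the degeneracies with $i>u$ to transverse orbits. Give the monomial $y^\alpha$ the weight $\prod|\sigma_j|^{\alpha_j}$. Let $\rho$ be the least weight in the Taylor expansion of $\psi$, and let $\psi_*$ be the sum of the terms of this weight. As $d\psi(0)\ne0$, we have $\rho\le|\sigma_1|$. So $\rho$ and $\psi_*$ depend only on the $(n-1)$-jet of $\psi$. Restrict $k$ to a sequence along which the powers of the orthogonal parts of the blocks of $B$ tend to the identity. Then
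\begin{equation}\label{psilim}
\rho^k\psi(B^{-k}y)\to\psi_*(y)\quad\text{in }C^1\text{ on bounded sets}.
\end{equation}
Using Lemma \ref{unfold}, shift $y_a$ slightly so that $\psi_*(y_a)\ne0$, keeping the transition of $\Gamma$. By \eqref{alt} and Lemma \ref{two}, either $(*)$ is reached or $\psi_*(y_a)>0$. Assume the latter.

Let the parameters $t_i$ with $i\in I_0$, $i>u$, vary in a small cube, and keep the other $t_i$ at zero. Write \eqref{coxeq} as $N^-\Pi_1(t)s_u\Pi_2(t)\delta N^+$. Then $\T(t)=g_t\T(0)g_t'$, where
\[
g_t=N^-\Pi_1(t)\Pi_1(0)^{-1}(N^-)^{-1},\qquad g_t'=(\delta N^+)^{-1}\Pi_2(0)^{-1}\Pi_2(t)\,\delta N^+ .
\]
The matrices $\Pi_j(t)$ are block diagonal for $E^u\oplus E^s$, and their $E^u$-blocks do not depend on $t$. Hence $g_t$ does not change the $y$-coordinate, and $g'_t$ preserves $E^u$.

Choose a continuous family of perturbations in which the transition of $\Gamma$ is $g_t\circ T\circ g_t'$ and that of $\Gamma_a$ is constant. The $n$-jet of $\phi$ is only reparametrized in the source, so the $(n-1)$-jet of $\psi$ is constant. Thus \eqref{psilim} holds uniformly on the cube. By Lemma \ref{two}, there are transverse two-round orbits $\Gamma^k(t)$, continuous on the whole cube, and they satisfy \eqref{sep}. As in Lemma \ref{focal}, we find $t$ such that distinct orbits $\Gamma^{k_i}(t)$ are $i$-degenerate, for all $i\in I_0$ with $i>u$. The orbit $\Gamma$ is still a tangency, and it is still $i$-degenerate for $i\in I_0$ with $i<u$.

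\step3 Protect the orbits just found, and remove their indices from $I_0$. Repeat Step 2 with time reversed; this replaces $i$ by $d-i$ and $u$ by $d-u$. We arrive at $(*)$.

\step4 From now on, protect the tangency. The saddle $L$ is related to another saddle. Apply Lemma \ref{simple} to the latter, and get a simple saddle $P$ without changing the matrix of $L$.

Let $\T$ be the matrix of one of the degenerate transverse orbits in $(*)$. Glue this orbit between transverse connections from $P$ to $L$ and back, prepared as in Lemma \ref{equal}. By Lemma \ref{delete}, the new homoclinic orbit of $P$ has the leading minors of $\mm_{out}D^k\T D^k\mm_{in}$. For each gap $i$ of $L$, the minor $\Delta_i$ is a non-zero multiple of $\Delta_i(\T)$. So the new orbit is transverse and inherits the degeneracies.

The indices in $I$ that are not gaps lie inside blocks of $L$, and we apply Lemma \ref{equal} to these blocks in turn. Now every $i\in I$ is a degenerate index of a transverse homoclinic orbit of $P$. Lemma \ref{focal} completes the proof.
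\end{proof}

\begin{lemma}\label{double}
Let $L$ have a homoclinic tangency and a transverse homoclinic orbit, and let $u-1$ be focal. Then a perturbation replaces the tangency by two homoclinic tangencies to $L$.
\end{lemma}

\begin{proof}
By Lemma \ref{transfer}, move the tangency to a regular saddle whose leading unstable block is a non-real pair. Let $\Gamma_a$ be a transverse homoclinic orbit of this saddle. Perturb so that the tangency is a fold, $d\psi(0)$ does not vanish on the leading plane, and $y_a$ has a non-zero component $\hat y_a$ in this plane.

Keeping the transitions, vary the argument of the pair over an interval of length $O(1/k)$. Then $B^{-k}$ equals $|\sigma_u|^{-k}R$ on the plane, where $R$ runs over all rotations. We have $|\sigma_u|^k\psi(B^{-k}y)\to d\psi(0)R\hat y$ in $C^1$, and the limit at $y_a$ takes both signs. By the two parts of Lemma \ref{two}, there is a two-round tangency for some $R$. The original tangency persists. Move both back to $L$.
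\end{proof}

\section{Homoclinic tangencies of all orders}\label{s5}

\subsection{Raising the corank}

\begin{lemma}\label{corank}
Let $c\ge2$. Let $L$ have a homoclinic tangency and a transverse homoclinic orbit, and let all $i\in J_c$ be focal. Then a perturbation replaces the tangency by two homoclinic tangencies to $L$, one of which has corank $c$.
\end{lemma}

\begin{proof}
Create a simple saddle $P$ related to $L$. By Lemmas \ref{double}, \ref{transfer} and \ref{cox}, we can create any number of homoclinic orbits of $P$ of type $s_u$, and keep one tangency to $L$. Lemma \ref{equal} gives any number of orbits of each type $s_i$, $i\in J_c$.

The permutation $\pi$ which interchanges $u-c+j$ and $u+j$, for $j=1,\ldots,c$, is a product of these transpositions. Gluing the corresponding orbits and using Lemma \ref{delete}, we get a homoclinic orbit with matrix $N^-\pi\delta N^+$. Since $N^+E^u=E^u$ and $N^-E^s=E^s$, its corank is $\dim(\pi E^u\cap E^s)=c$. Move it to $L$.
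\end{proof}

\subsection{Raising the order}

The parameters $\zeta$ now take part. Assign to the monomial $t^\alpha\zeta^\beta$ the \textit{bidegree} $(|\alpha|+|\beta|,|\beta|)$, and order bidegrees lexicographically. Fix $(p,q)>(1,0)$. The germs whose Taylor coefficients of bidegrees at most $(p,q)$ vanish form an ideal $\mathfrak a$. We write $\equiv$ for congruence modulo $\mathfrak a$. This ideal is preserved by all substitutions $t=\theta(t',\zeta)$ with $\theta(0,0)=0$.

Suppose that $\Phi\equiv R$, where $R$ is a polynomial of pure bidegree $(p,q)$. Then the equivalence \eqref{equiv} replaces $R$ by $C(0)R(\partial_t\theta(0)t,\zeta)$. So $R$ is defined up to linear changes in the variable $t$ and in the target. We call it the \textit{$(p,q)$-part} of the tangency; it may be zero.

\begin{lemma}\label{add}
Let a $c$-scalar saddle have two homoclinic tangencies $\Gamma,\widetilde\Gamma$ of corank $c$ whose splitting functions vanish in all bidegrees below $(p,q)$. There are representatives $R,\widetilde R$ of their $(p,q)$-parts with the following property, possibly after interchanging $\Gamma$ and $\widetilde\Gamma$. For any $C,\Theta\in GL(c,\R)$ with $\det(C\Theta^{-1})>0$, a perturbation creates a corank-$c$ tangency with a splitting function
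\[
\Phi^{new}\equiv R(t,\zeta)+C\widetilde R(\Theta t,\zeta).
\]
\end{lemma}

\begin{proof}
By nonresonance, $\lambda\gamma\ne1$. Assume $\lambda\gamma<1$; the other case follows by reversing time. Denote the coordinates by $(v,y,x,w)$, where $y,x\in\R^c$ are the leading unstable and leading stable ones. Write $D(\zeta)=\diag(\widehat B,B,A,\widehat A)$, with $B(0)=\gamma I$ and $A(0)=\lambda I$.

\step1 We first arrange that the jets $T(E^u)$ and $\widetilde T^{-1}(E^s)$ are graphs:
\begin{align*}
T(E^u):&\quad y=F(x,v,\zeta),\quad w=H(x,v,\zeta);\\
\widetilde T^{-1}(E^s):&\quad x=\widetilde F(y,w,\zeta),\quad v=\widetilde H(y,w,\zeta).
\end{align*}
The linear maps preserving $E^s$ act transitively on the $u$-planes that meet $E^s$ in dimension $c$. So the first graph property holds after composing $T$ with a generic such map close to the identity. This does not change the splitting function. The second is symmetric. The germs $\Phi=F(x,0,\zeta)$ and $\widetilde\Phi=\widetilde F(y,0,\zeta)$ are splitting functions. Define $R,\widetilde R$ by $\Phi\equiv R$ and $\widetilde\Phi\equiv\widetilde R$.

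\step2 By the polar decomposition, $C\Theta^{-1}$ is a product of two real matrix exponentials. So $C=e^{-\Xi_2}\Theta e^{-\Xi_1}$ for some matrices $\Xi_1,\Xi_2$. Put
\[
a=p-q,\qquad\varrho=(\lambda\gamma)^{k/(a+1)},\qquad\nu=\lambda^k\varrho^{-1}e^{\Xi_1}\Theta^{-1}.
\]
Since $(\lambda\gamma)^k\le\varrho\le1$, we have $\nu=O(\gamma^{-k})$. We apply Lemma \ref{glue} with the following changes:
\[
A_k=Ae^{\Xi_1/k},\qquad B_k=Be^{\Xi_2/k},\qquad\widetilde F\mapsto\widetilde F+\nu y,\qquad F\mapsto F+\mu(x,\zeta).
\]
Here $\mu$ is a small polynomial without constant term, to be chosen. At $\zeta=0$, we have $A_k^k=\lambda^ke^{\Xi_1}$ and $B_k^{-k}=\gamma^{-k}e^{-\Xi_2}$. The jets in $\zeta$ of $\lambda^{-k}A_k^k$ and $\gamma^kB_k^{-k}$ grow at most polynomially in $k$. The jets of $\lambda^{-k}\widehat A^k$ and $\gamma^k\widehat B^{-k}$ are exponentially small.

Let $(x,w)$ be the stable coordinates at the start of the passage, and $(v,y)$ the unstable coordinates at its end. The equations of $W^u\cap W^s$ for the glued orbit are
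\begin{align*}
B_k^{-k}y&=F(x,\widehat B^{-k}v,\zeta)+\mu(x,\zeta),& w&=H(x,\widehat B^{-k}v,\zeta),\\
A_k^kx&=\widetilde F(y,\widehat A^kw,\zeta)+\nu y,& v&=\widetilde H(y,\widehat A^kw,\zeta).
\end{align*}
The equations on the right give $v$ and $w$ as functions of $(x,y,\zeta)$ with bounded jets. Substituting them, and setting $y=\varrho\Theta\eta$, we obtain
\begin{align}
0&=\Phi(x,\zeta)+\mu(x,\zeta)-\varrho B_k^{-k}\Theta\eta+\gamma^{-k}\epsilon_1(x,\varrho\Theta\eta,\zeta),\label{e1}\\
\eta&=\lambda^{-k}e^{-\Xi_1}A_k^kx-\lambda^{-k}e^{-\Xi_1}\widetilde\Phi(\varrho\Theta\eta,\zeta)+\epsilon_2(x,\varrho\Theta\eta,\zeta).\label{e2}
\end{align}
The functions $\epsilon_1,\epsilon_2$ vanish at the origin, do not depend on $\mu$, and have exponentially small jets.

\step3 Since $\partial_y\widetilde\Phi(0)=0$, equation \eqref{e2} determines $\eta(x,\zeta)$. Let $\eta_0$ be its solution when the term with $\widetilde\Phi$ is dropped. The jets of $\eta_0$ grow at most polynomially, and $\partial_x\eta_0(0)=I+o(1)$.

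We look for $\eta\equiv\eta_0+\eta_1$, with $\eta_1$ of pure bidegree $(p,q)$. Then $\partial_x\eta_1(0)=0$, and so
\[
\widetilde\Phi(\varrho\Theta\eta,\zeta)\equiv\varrho^a\widetilde R(\Theta\,\partial_x\eta_0(0)x,\zeta).
\]
The product of $\eta_1$ with any germ vanishing at the origin lies in $\mathfrak a$. Hence $\eta_1$ enters $\epsilon_1$ and $\epsilon_2$ only through their linear parts at the origin. Thus \eqref{e2} is solved by
\[
\eta_1=-\lambda^{-k}\varrho^a\big(e^{-\Xi_1}\widetilde R(\Theta x,\zeta)+o(1)\big).
\]
Here and below, $o(1)$ is a polynomial without constant term whose coefficients tend to zero.

Now substitute $\eta$ into \eqref{e1}; its right-hand side becomes the new splitting function. The terms produced by $\eta_0$ are $o(1)$, because they carry the factor $\gamma^{-k}$. Since $\varrho\eta_1=O(\gamma^k)$, its contribution to $\gamma^{-k}\epsilon_1$ is also $o(1)$. Finally, $(\lambda\gamma)^{-k}\varrho^{a+1}=1$ gives
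\[
-\varrho B_k^{-k}\Theta\eta_1\equiv e^{-\Xi_2}\Theta e^{-\Xi_1}\widetilde R(\Theta x,\zeta)+o(1).
\]
Therefore $\Phi^{new}\equiv R+C\widetilde R(\Theta x,\zeta)+\mu+o(1)$, where $o(1)$ does not depend on $\mu$. Choose $\mu$ to cancel it. Then $\partial_x\Phi^{new}(0)=0$, so the corank is $c$.
\end{proof}

\begin{proposition}\label{main}
Let $c\ge2$. Let $L$ have a homoclinic tangency and a transverse homoclinic orbit, and let all $i\in J_c$ be focal. Let $1\le c'\le c$, and let $\Phi:\R^{c'}\times\R^\ell\to\R^{c'}$ be a polynomial with $\Phi(0,0)=0$ and $\partial_t\Phi(0,0)=0$. For any $n$, a perturbation replaces the tangency by two homoclinic tangencies to $L$, one of which has the splitting function $\Phi+O(|(t,\zeta)|^{n+1})$.
\end{proposition}

\begin{proof}
List the monomials $t^\alpha\zeta^\beta e_j$, $j=1,\ldots,c$, of bidegrees above $(1,0)$, in order of non-decreasing bidegree. Say that a corank-$c$ tangency has \textit{level} $N$ if the first $N$ coefficients of one of its splitting functions vanish. We prove by induction that a perturbation replaces a tangency by a tangency of level $N$ and a spare tangency. The case $N=0$ is Lemma \ref{corank}.

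Applying the induction hypothesis twice, we get two tangencies of level $N$ and a spare one. Protect them, create a $c$-scalar saddle by Lemma \ref{scalar}, and move the first two tangencies to it. Let the $(N+1)$-th monomial be $t^\alpha\zeta^\beta e_j$, of bidegree $(p,q)$. The polynomials from Lemma \ref{add} have the form
\[
R=C_1R_*(\Theta_1t,\zeta),\qquad\widetilde R=C_2\widetilde R_*(\Theta_2t,\zeta),
\]
where the first $N$ coefficients of $R_*$ and $\widetilde R_*$ vanish. If the next coefficient of either of them vanishes, we are done.

Otherwise, take $\Theta=\Theta_2^{-1}\Theta_1$ and $C=C_1\Lambda C_2^{-1}$, with an invertible diagonal $\Lambda$. The new $(p,q)$-part is equivalent to $R_*+\Lambda\widetilde R_*$, whose first $N$ coefficients vanish. Choose $\Lambda_{jj}$ so that the next one vanishes too. Since $c\ge2$, the sign of another diagonal entry can be chosen to give $\det(C\Theta^{-1})>0$. Lemma \ref{add} yields a tangency of level $N+1$, which we move to $L$.

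For large $N$, the $n$-jet of the splitting function is zero. Write $T(E^u)$ as a graph, as in Step 1 of Lemma \ref{add}; this does not require a scalar saddle. By Lemma \ref{unfold}, we can add to $F$ a small multiple of
\[
\big(\Phi(x_1,\ldots,x_{c'},\zeta),\,x_{c'+1},\ldots,x_c\big).
\]
Eliminating the last $c-c'$ variables gives the required splitting function.
\end{proof}

\subsection{Proofs of Theorems \ref{t1}--\ref{t4}}

\textit{Finite regularity.} If $r<\infty$, we first approximate the map, or the family, by a $C^\infty$ one with the same 1-jet along $L$. The manifolds $W^u,W^s$ change little in $C^1$, and the bundles $E_i,F_i$ change little in $C^0$. Composing with a $C^\infty$-small diffeomorphism, supported near a point of the given tangency and affine in a smaller neighborhood, we restore its position of order 1. So we may assume that $r=\infty$ or $r=\omega$.

\textit{Infinitely many tangencies.} Suppose that the hypotheses of Proposition \ref{main} hold. Enumerate the pairs $(c',n)$ so that each appears infinitely often. For each pair in turn, apply the proposition with $\Phi=(t_1^{n+1},\ldots,t_{c'}^{n+1})$ and jets of order $n+1$, protecting all tangencies already built. The spare tangency and the focal indices allow us to continue.

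Let the sizes of the perturbations decrease fast enough. In the analytic case, they are measured on one complex neighborhood, which is possible because the $X_j$ are polynomials. Then the maps converge to a diffeomorphism close to $f$, and the tangencies converge to distinct orbits in $\mathcal V$. Having corank at least $c'$ with zero $n$-jet of the reduced equation is a closed condition. Having corank at most $c'$ and a non-zero $(n+1)$-jet is an open one. So the limit orbits have the prescribed coranks and orders.

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t2}]
The implication (c)$\Rightarrow$(b) is trivial, and (b)$\Rightarrow$(a) follows from Lemma \ref{dom}. Assume (a). Proposition \ref{robust}, with $I=J_c$, gives a map $g$ close to $f$ which satisfies the hypotheses of Proposition \ref{main}. The construction above then gives (c).

If $r\ge2$, the Newhouse Theorem gives an open subset of $\mathcal N(L)$ arbitrarily close to $g$. The indices in $J_c$ are focal there, so the last assertion follows from part 2 of Theorem \ref{t3}, proved next. Theorem \ref{t1} follows from Theorem \ref{t2} and Lemma \ref{dom}.
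\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
If $f\in\mathcal U$ has a tangency of corank larger than $c$, then $\kappa\ge c+1$ for it. By Proposition \ref{robust}, some $g\in\mathcal U$ has $c(g)\ge c+1$. This proves part 1.

For part 2, perturb $f\in\mathcal U$ to have a tangency. Proposition \ref{robust}, with $I=\varnothing$, adds a transverse homoclinic orbit, and the construction above applies. The periodic orbits of $\Omega$ are countable in number and related to $L$. So we can include their pairs in the enumeration, and use Lemma \ref{transfer} at each step.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Take $g$ close to $f_0$ with a homoclinic tangency to $L$, and replace the family by $\operatorname{pr}(f_\zeta+g-f_0)$. Apply Proposition \ref{robust} with $I=\varnothing$, and then Proposition \ref{main}.
\end{proof}

\section{Universal dynamics}

\begin{proof}[Proof of Theorem \ref{t5}]
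Fix a polynomial $\Psi$, a finite $s\le r$ and $\delta>0$. The families which have an iteration of the form \eqref{cross}, with remainders smaller than $\delta$ in $C^s$, form an open set. It suffices to prove that this set is dense, and to intersect over countably many choices of $\Psi,s,\delta$.

\step1 We may assume that the hypotheses hold at an interior parameter value, which we take as $\zeta=0$. Fix $n\ge\max(2,\deg\Psi)$. As in the proof of Theorem \ref{t4}, create a corank-$c$ tangency whose splitting function has zero $n$-jet. By Lemmas \ref{scalar} and \ref{transfer}, move it to a $c$-scalar saddle with $\lambda\gamma<1$. Use the coordinates of Lemma \ref{add}, and put $\xi=(x,w)$ and $A_s=\diag(A,\widehat A)$.

The $E^u$-block of the transition matrix has rank $u-c$. After composing on both sides with generic linear maps of $E^u$ close to the identity, $\partial\overline v/\partial v$ is invertible. So the global map can be written as
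\[
\overline y=G_1(y,\xi,\overline v,\zeta),\qquad(\overline\xi,v)=G_2(y,\xi,\overline v,\zeta).
\]
The germ $G_1(y,0,0,\zeta)$ is a splitting function, hence its $n$-jet is zero.

\step2 Put $\varrho=\gamma^{-k/(n-1/2)}$. The coefficients of the polynomial $\gamma^{-k}\varrho\,\Psi(y/\varrho,\zeta/\varrho)$ are $O(\gamma^{-k}\varrho^{1-n})$, so they tend to zero. Center the coordinates at the points $p,q$ from the proof of Lemma \ref{glue}, for the cycle formed by this one orbit. By that proof, a perturbation makes the $n$-jet of the global map at these points equal to that of $(G_1,G_2)$, with this polynomial added to $G_1$. A small constant term is allowed, by Lemma \ref{unfold}. The higher derivatives stay bounded.

As coordinates for the first-return map, take $\xi$ at the start of the passage and $(v,y)$ at its end. With the perturbed $G_1,G_2$, this map is
\[
B^{-k}\overline y=G_1(y,A_s^k\xi,\widehat B^{-k}\overline v,\zeta),\qquad(\overline\xi,v)=G_2(y,A_s^k\xi,\widehat B^{-k}\overline v,\zeta).
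\]

\step3 Rescale by $y=\varrho Y$, $\zeta=\varrho Z$ and $(\xi,v)=k\varrho\,(X,V)$. On bounded sets, $\gamma^kB^{-k}=I+O(k\varrho)$. In the $C^s$ norm, we get
\begin{align*}
\overline Y&=\Psi(Y,Z)+O(k\varrho)+O(\gamma^k\varrho^n)+O\big(k\gamma^k(\|A_s^k\|+\|\widehat B^{-k}\|)\big),\\
(\overline X,V)&=O(1/k).
\end{align*}
All the remainders tend to zero, because $\gamma^k\varrho^n=\varrho^{1/2}$, $\lambda\gamma<1$, and the multipliers of $\widehat B$ exceed $\gamma$ in modulus. Fix a large $k$, and approximate the finitely smooth chart by a $C^\infty$ one. This proves the density.
\end{proof}

\end{document}
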